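\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\lin}{\mathrm{lin}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title{Renormalized Solutions to Quadratic Stochastic Wave Equations with Variable Coefficients in Three Dimensions}
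\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct renormalized solutions to the quadratic stochastic wave equation on a closed three-dimensional manifold, for a wave operator with smooth coefficients depending on time and space. The forcing is a space-time white noise, or its image under a pseudo-differential operator of order $\alpha<1/4$, and Gaussian initial data of the same regularity are allowed. The solutions of the regularized equations converge up to the blow-up time of the limit, also in the presence of caustics. The exponent is sharp on every background, in the sense that the variance of the second Picard iterate diverges at $\alpha=1/4$. This extends the theorem of Gubinelli, Koch and Oh, which concerns the flat torus and $\alpha=0$. The main tool is an estimate for the pointwise product of the Schwartz kernels of two Fourier integral operators.
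\end{abstract}

{\bf 2020 Mathematics Subject Classification:} Primary: 35L71, 60H15; Secondary: 35S30, 58J45, 60L40

\bigskip

{\bf Keywords:} stochastic wave equation, renormalization, variable coefficients, Fourier integral operators, random operators

\section{Introduction}

The last decade has produced a solution theory for nonlinear wave equations whose random forcing is so rough that the solution is not a function. A basic model in three space dimensions is the stochastic partial differential equation (SPDE)
\begin{equation}\label{eq:formal}
 \cL u=\kappa(t,x)\,(u^2-\infty)+B(t)\dot W .
\end{equation}
Here $\cL$ is a wave operator, $\kappa$ is a smooth real function, $\dot W$ is a space-time white noise, and $B(t)$ is a pseudo-differential operator of order $\alpha\ge0$ in space. The solution $Z$ of the linear equation has spatial regularity just below $-1/2-\alpha$, so $u^2$ is undefined. One therefore replaces $B$ by smoothing operators $B_n$, with linear solutions $Z_n$, and asks whether the solutions of
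\begin{equation}\label{eq:reg}
 \cL u_n=\kappa\,\big(u_n^2-\E Z_n^2\big)+B_n\dot W
\end{equation}
converge.

After their two-dimensional work \cite{GKO1}, Gubinelli, Koch and Oh \cite{GKO2} proved this, locally in time, for $\cL=\partial_t^2+1-\Delta$ on the flat three-torus and $B=1$. Further three-dimensional models are treated in \cite{OOT,Br,BDNY,Zh}. For the quadratic equation in two dimensions, rougher noise is treated in \cite{De,OO,LLLOT}. Oh and Okamoto \cite{OO} also showed that on the three-torus the second Picard iterate diverges for $\alpha\ge1/4$. All these works assume constant coefficients.

On curved spaces much less is known. Oh, Robert and Tzvetkov \cite{ORT} solved the renormalized equations on compact surfaces. On three-manifolds, Burq and Tzvetkov \cite{BT} treated random data of positive regularity, and Bailleul, Dang, Ferdinand and T\^o \cite{BDFT} treated the parabolic $\Phi^4_3$ equation. The difficulty with \eqref{eq:formal} is that the one derivative gained from the Duhamel integral does not suffice. The proof in \cite{GKO2} gains another half derivative from multilinear dispersion, and it needs a cancellation in a frequency sum that is not absolutely convergent. Both are obtained from explicit Fourier series. As far as we know, \eqref{eq:formal} has not been solved on any curved three-dimensional background.

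Here we solve it for every operator
\begin{equation}\label{eq:L}
 \cL=\partial_t^2-\Delta_{g(t)}+\cL_1\qquad\text{on }[0,T]\times\Sigma ,
\end{equation}
where $\Sigma$ is a closed three-manifold, $g(t)$ is a smooth family of Riemannian metrics, $\cL_1$ is a first-order differential operator in $(t,x)$ with smooth real coefficients, and $T>0$ is arbitrary. Our main result, Theorem \ref{thm:main}, states that for every $\alpha<1/4$ the solutions of \eqref{eq:reg} converge on the whole interval of existence of the limit, and that the limit does not depend on the regularization. Theorem \ref{thm:sharp} shows that the divergence at $\alpha=1/4$ occurs for every operator \eqref{eq:L}. We do not optimize the deterministic part of the data: we take it in $H^{3/4}\times H^{-1/4}$, whereas \cite{GKO2} allows any regularity above $1/4$.

Several ideas come from earlier work. The paracontrolled decomposition, in which a random operator is treated as part of the data, and the flat form of the cancellation are due to \cite{GKO2}; see also the sine cancellation in \cite{Br,BDNY}. Bounding random operators by norms of their coefficient tensors follows \cite{DNY}, and \cite{Ka} explains the link with the non-commutative Khintchine inequality. Young and rough integrals in the interaction representation are used in \cite{Gu,CLO}. For linear hyperbolic SPDEs with variable coefficients, Ascanelli and S\"u\ss{} \cite{AS} estimate second moments through the partial Fourier transform of the Schwartz kernel of the propagator. We apply this transform to a product of two kernels. The resulting bilinear estimate is a variable-coefficient relative of those in \cite{FK}; for Schatten-class Strichartz estimates on manifolds see \cite{WZZ}.

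The argument is divided into a probabilistic part and a microlocal part.

In Section \ref{sec:prob} we list four conditions on second moments, none of which involves stationarity. Theorem \ref{thm:abstract} shows that they imply convergence.

In Section \ref{sec:app} we verify these conditions. Section \ref{sec:micro} contains the estimate for products of kernels, Proposition \ref{prop:product}, which takes the place of lattice point counting. Section \ref{sec:bilinear} turns it into a Hilbert--Schmidt estimate for pairs of waves, with an improvement under a null condition. In Section \ref{sec:below} we prove the main theorem. There the null condition follows from the symmetry of the covariance operator of the linear solution. Section \ref{sec:above} deals with $\alpha\ge1/4$.

We use the following notation. We set $A(t)=(1-\Delta_{g(t)})^{1/2}$ and $\Lambda=A(0)$. Integrals over $\Sigma$, kernels, transposes $^\top$ and adjoints $^*$ refer to the volume of $g(0)$. We write $H^s=\Lambda^{-s}L^2(\Sigma)$ and $\bH^s=H^s\times H^s$, and $\Psi^m$ denotes the pseudo-differential operators with symbols in $S^m=S^m_{1,0}$. An operator \emph{has order} $m$ if it maps $H^s$ boundedly to $H^{s-m}$ for all $s$. The letters $L,M,N$ range over $1,2,4,\dots$, and $P_N$ is the spectral projection of $\Lambda$ onto $[N,2N)$. By Weyl's law its rank is $O(N^3)$. The letters $I,I'$ denote subintervals of $[0,T]$, and $I'<I$ means that $I'$ lies to the left of $I$. The symbol $\lessapprox$ means $\lesssim$ up to an arbitrarily small power of the largest frequency involved. Finally, $\|\cdot\|$ is the norm of $\bH^0$ or the operator norm on it, and $\|X\|_p=(\E\|X\|^p)^{1/p}$.

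\section{Random operators and renormalized solutions without spatial homogeneity}\label{sec:prob}

We first pass to a mild formulation. If $\cL v=F$, then $\mathbf v=(v,A^{-1}\partial_tv)^\top$ satisfies
\begin{equation}\label{eq:system}
 \partial_t\mathbf v=\mathcal A\mathbf v+e_2A^{-1}F,\qquad
 \mathcal A=JA+\mathcal A_0,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{equation}
where $\mathcal A_0(t)$ is a smooth family of real matrices in $\Psi^0$ and $e_1,e_2$ is the standard basis. By the energy estimate, the propagator $\cU(t,t')$ of $\mathcal A$ has order $0$. We put
\[ S(t)=e_1^\top\cU(t,0),\qquad R(t)=\cU(0,t)e_2A(t)^{-1}. \]
These operators have orders $0$ and $-1$, and $v=Sf$ solves $\cL v=F$ if $\partial_tf=RF$.

Let $W$ be a cylindrical Wiener process on $L^2(\Sigma)$, and let $W^0=(W^0_1,W^0_2)$ be an independent white noise on $\bH^0$. A \emph{smoothing pair} $\bB=(B,B^0)$ consists of real operators $B\in C^\infty([0,T];\Psi^{-\infty})$ and $B^0\in\Psi^{-\infty}$. It defines
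\begin{equation}\label{eq:Z}
 \Gamma(t)=B^0W^0+\int_0^tR(r)B(r)\,dW(r),\qquad Z(t)=S(t)\Gamma(t),
\end{equation}
and the Cauchy problem
\begin{equation}\label{eq:cauchy}
\begin{cases}
 \cL u=\kappa\,(u^2-\E Z^2)+B\dot W,\\
 u(0)=u_0+B^0W_1^0,\qquad \partial_tu(0)=u_1+\Lambda B^0W^0_2 .
\end{cases}
\end{equation}
We fix $f_0=(u_0,\Lambda^{-1}u_1)^\top\in\bH^{3/4}$. Solutions of \eqref{eq:cauchy} are taken with $(u,\partial_tu)$ continuous in $H^{3/4}\times H^{-1/4}$. They are unique, because $H^{3/4}\subset L^4$. The substitution $u=Z+Sf$ turns \eqref{eq:cauchy} into
\begin{equation}\label{eq:mild}
 f=f_0+Y+2\cT f+\mathcal R\big((Sf)^2\big),
\end{equation}
where
\[ \mathcal RF(t)=\int_0^tR(r)[\kappa F](r)\,dr,\qquad Y=\mathcal R(Z^2-\E Z^2),\qquad \cT f=\mathcal R(Z\,Sf). \]
We write $\dot\cT(r)=R(r)\,\kappa(r)Z(r)\,S(r)$, where functions act by multiplication, and we set $\cT_I=\int_I\dot\cT\,dr$ and $Y_I=\int_I\dot Y\,dr$.

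\begin{assumption}\label{ass}
There are $\beta,\gamma_0\in(1/2,3/4)$ and a seminorm $|\cdot|$ on smoothing pairs such that, with
\[ \fn(M,L)=\min\big(L^\beta M^{-1/2},\,LM^{\beta-3/2}\big), \]
the following bounds hold uniformly for $|\bB|\le1$ and $\|w\|\le1$.
\begin{itemize}
\item[\bf(A1)] The operators $\Lambda^{3/2-\beta}B^0$ and $\Lambda^{3/2-\beta}R(r)B(r)$ are $L^2$-bounded.
\item[\bf(A2)] The Gaussian matrix $X=P_L\cT_IP_M$ satisfies
\[ \|Xw\|_2\lesssim|I|^{\gamma_0}L^{-1}\fn(M,L),\qquad \|X^\top w\|_2\lesssim|I|^{\gamma_0}L^{-1}\fn(L,M). \]
\item[\bf(A3)] $\|\langle Y_I,P_Lw\rangle\|_2\lesssim|I|^{\gamma_0}L^{2\beta-3}$.
\item[\bf(A4)] $\|P_L\,\E[\cT_I\cT_{I'}]\,P_M\|\lesssim|I|^{\gamma_0}|I'|^{\gamma_0}L^{-3/2}M^{2\beta-3/2}$ whenever $I'<I$.
\end{itemize}
\end{assumption}

We need three facts about Gaussian variables. First, all moments of a Hilbert-valued Wiener chaos of fixed order are equivalent \cite{Ja}. Second, a centered Gaussian matrix $X$ with at most $d$ rows and columns satisfies the non-commutative Khintchine inequality \cite[Theorem 4.1.1]{Tr}
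\begin{equation}\label{eq:nck}
 \|X\|_p\lesssim_p\sqrt{\log 2d}\;\max\big(\|\E X^\top X\|,\|\E XX^\top\|\big)^{1/2}.
\end{equation}
Third, let $X$ have entries in the first chaos, and let the matrix or vector $F$ have entries in the $k$-th chaos. The component $X\diamond F$ of $XF$ in the chaos of order $k+1$ satisfies
\begin{equation}\label{eq:wick}
 \E\|X\diamond F\|_\HS^2\le(k+1)\,\|\E X^\top X\|\;\E\|F\|_\HS^2 .
\end{equation}
Indeed, symmetrization does not increase the norm of a kernel. So the left side is at most $(k+1)\E\|\tilde XF\|^2_\HS$, with $\tilde X$ an independent copy of $X$.

Fix $1/2<\gamma<\gamma_1<\gamma_0$. The next lemma takes care of the time variable.

\begin{lemma}\label{lem:young}
Let $F(r)$ and $F(r,r')$ be continuous random functions with values in the operators between two Euclidean spaces, whose suprema have all moments. Let $p$ be large. The following statements hold with constants independent of the dimensions.
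\begin{itemize}
\item[(i)] If $\|\int_IF\|_p\le C_0|I|^{\gamma_0}$ for all $I$, then the norm of $f\mapsto\int_0^tFf\,dr$ from $C^\gamma$ to $C^{\gamma_1}$ is $O(C_0)$ in $L^p(\Omega)$.
\item[(ii)] Let $F_{I,I'}=\int_I\int_{I'}1_{r'<r}F(r,r')\,dr'dr$. If $\|F_{I,I'}\|_p\le C_0|I|^{\gamma_0}|I'|^{\gamma_0}$ for $I'<I$, then this holds up to a constant for all $I,I'$. Moreover, the conclusion of (i) holds for $f\mapsto\int_0^t\int_0^rF(r,r')f(r')\,dr'dr$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (ii); the same argument with one parameter gives (i). The set $\{r'<r\}\cap(I\times I')$ consists of boundedly many rectangles $I_1\times I_1'$ with $I_1'<I_1$, and of the triangle over $I\cap I'$. The triangle is a union over $j\ge1$ of $2^{j-1}$ such squares of side $2^{-j}|I\cap I'|$. Since $2\gamma_0>1$, the bounds can be summed.

Next apply a union bound to dyadic rectangles, and decompose arbitrary intervals into dyadic ones. For $1/p<\gamma_0-\gamma_1$ this gives $\|F_{I,I'}\|\le C_1|I|^{\gamma_1}|I'|^{\gamma_1}$ for all $I,I'$, with a random constant satisfying $\|C_1\|_p\lesssim C_0$. The increment over $I$ of the image of $f$ is the Young integral of $f$ against $r'\mapsto F_{I,[0,r']}$. Since $\gamma+\gamma_1>1$, Young's inequality bounds it by a constant times $C_1|I|^{\gamma_1}\|f\|_{C^\gamma}$.
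\end{proof}

The lemma also covers vector-valued $F$, by taking $f=1$. We now split $\cT$ according to whether it raises or lowers the frequency:
\[ \cT^\uparrow=\sum_{L\ge M}P_L\cT P_M,\qquad\cT^\downarrow=\sum_{L<M}P_L\cT P_M,\qquad \mathcal Q=\cT^\downarrow\cT^\uparrow,\qquad V=\cT^\downarrow Y. \]
For a smoothing pair, $\dot\cT(r)$ has order $-1$, so these series converge absolutely and may be rearranged. Let $\cX^s=C^\gamma([0,T];\bH^s)$. Let $\cX^s_+$ consist of the elements of $C^{\gamma_1}([0,T];\bH^s)$ that vanish at $t=0$. Finally, let $\mathcal E=\{f\in\cX_+^0:Sf\in L^{16}_tL^4_x\}$, with its natural norm.

\begin{proposition}\label{prop:data}
Under Assumption \ref{ass}, the norms of
\[ Y\in\mathcal E,\quad \cT^\uparrow:\cX^0\to\mathcal E,\quad \cT^\downarrow:\cX^{3/4}\to\cX_+^{3/4},\quad \mathcal Q:\cX^0\to\cX^{3/4}_+,\quad V\in\cX_+^{3/4} \]
are bounded in $L^p(\Omega)$ for every $p<\infty$, uniformly for $|\bB|\le1$. In these norms, $\Xi=(Y,\cT^\uparrow,\cT^\downarrow,\mathcal Q,V)$ is a Lipschitz function of $\bB$ on $|\cdot|$-bounded sets.
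\end{proposition}

\begin{proof}
We estimate the increments of each frequency block and then apply Lemma \ref{lem:young}. The factors $|I|^{\gamma_0}$ and $|I'|^{\gamma_0}$ are omitted. Each block will be bounded by a negative power of its largest frequency, which makes the series converge.

\smallskip\noindent{\it First step: The terms $Y$, $\cT^\uparrow$ and $\cT^\downarrow$.}
By (A2) and \eqref{eq:nck},
\begin{equation}\label{eq:first}
 \|P_L\cT_IP_M\|_p\lessapprox L^{-1}\max(L,M)^\beta\min(L,M)^{-1/2}.
\end{equation}
For $L<M$, the norm of this block on $\bH^{3/4}$ is thus $\lessapprox M^{\beta-3/4}$. For $L\ge M$, its norm on $\bH^0$ is $\lessapprox L^{\beta-1}M^{-1/2}$. Summing (A3) over an orthonormal basis gives
\begin{equation}\label{eq:Y}
 \|P_LY_I\|_p\lesssim L^{2\beta-3/2}.
\end{equation}

It remains to obtain the $L^4_x$ bounds. The inequality $\|h\|_{L^\infty}^2\lesssim\|h\|_{H^1}\|h\|_{H^2}$ shows that $(S(t)P_Lw)(x)=\langle w,e_{t,x}\rangle$, with $e_{t,x}=P_Le_{t,x}$ and $\|e_{t,x}\|\lesssim L^{3/2}$. By (A3), all moments of $SP_LY$ at a fixed point $(t,x)$ are $O(L^{2\beta-3/2})$. This settles $Y$.

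For $L\ge M$, apply Lemma \ref{lem:young}(i) to the row $e_{t,x}^\top\dot\cT P_M$, using the second bound in (A2). We get
\[ |(SP_L\cT P_Mf)(t,x)|\le C(t,x)\|f\|_{\cX^0},\qquad\|C(t,x)\|_p\lesssim L^{\beta-1}M . \]
This is a bound from $\cX^0$ to $L^p_{t,x}$. We interpolate it, for large $p$, with the bound $L^{\beta-1}M^{-1/2}$ in $L^\infty_tL^2_x$. The norm from $\cX^0$ to $L^{16}_tL^4_x$ is then $\lessapprox L^{\beta-1}M^{1/4}\le L^{\beta-3/4}$.

\smallskip\noindent{\it Second step: Expectations.}
Let $I'<I$, $X=P_L\cT_IP_N$ and $X'=P_N\cT_{I'}P_M$. Put
\[ k_{L,M}=L^{-1}\max(L,M)^{2\beta-3/2}\min(L,M)^{-1/2}. \]
The Cauchy--Schwarz inequality and (A2) give
\[ \|\E XX'\|\lesssim\frac{\fn(L,N)\,\fn(M,N)}{LN}\le L^{-1}N^\beta\max(L,M)^{\beta-3/2}\min(L,M)^{-1/2}. \]
The sum of these bounds over $N\le\max(L,M)$ is $O(k_{L,M})$. The sum of $\E XX'$ over all $N$ is the operator in (A4), and it is also $O(k_{L,M})$ because $\beta>1/2$. By subtraction,
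\begin{equation}\label{eq:mean}
 \Big\|\sum_{N>N_0}\E XX'\Big\|\lesssim k_{L,M}\qquad\text{for every }N_0\le\max(L,M).
\end{equation}

\smallskip\noindent{\it Third step: The operator $\mathcal Q$.}
It is the sum of $P_L\cT P_N\cT P_M$ over $N>\max(L,M/2)$. Its expectation is controlled by \eqref{eq:mean}, since $L^{3/4}k_{L,M}\le\max(L,M)^{2\beta-3/2}$. For the centered part $X\diamond X'=XX'-\E XX'$ we have two bounds. From \eqref{eq:first},
\[ \|X\diamond X'\|_p\le2\|X\|_{2p}\|X'\|_{2p}\lessapprox L^{-3/2}M^{-1/2}N^{2\beta-1}. \]
On the other hand, (A2) gives $\|\E X^\top X\|^{1/2}\lesssim N^{\beta-3/2}$ and $(\E\|X'\|_\HS^2)^{1/2}\lesssim MN^{\beta-1}$. Hence \eqref{eq:wick} yields
\[ \|X\diamond X'\|_p\lesssim MN^{2\beta-5/2}. \]
The geometric mean of the two bounds is
\[ L^{-3/4}M^{1/4}N^{2\beta-7/4}\le L^{-3/4}N^{2\beta-3/2}, \]
which is what we need.

\smallskip\noindent{\it Fourth step: The term $V$.}
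It is the sum of $P_L\cT P_NY$ over $N>L$. Wick's formula gives
\[ \dot\cT(r)P_N\dot Y(r')=\dot\cT(r)P_N\diamond\dot Y(r')+2\,\E\big[\dot\cT(r)P_N\dot\cT(r')\big]\Gamma(r'). \]
By \eqref{eq:wick} and \eqref{eq:Y}, the first term contributes at most $L^{3/4}N^{\beta-3/2}N^{2\beta-3/2}\le N^{3\beta-9/4}$ in $\bH^{3/4}$.

For the second term, fix $L,M$ and let
\[ F(r,r')=\sum_{N>L}\E\big[P_L\dot\cT(r)P_N\dot\cT(r')P_M\big]. \]
By \eqref{eq:mean} and Lemma \ref{lem:young}(ii), $\|F_{I,I'}\|\lesssim k_{L,M}$ for all $I,I'$. The stochastic Fubini theorem gives
\[ \int_I\int_0^rF(r,r')\Gamma(r')\,dr'dr=F_{I,[0,T]}B^0W^0+\int_0^TF_{I,[s,T]}R(s)B(s)\,dW(s). \]
These operators have rank $O(\min(L,M)^3)$. By (A1) and the It\^o isometry, the moments of this vector in $\bH^{3/4}$ are bounded by a constant times
\[ L^{3/4}k_{L,M}\min(L,M)^{3/2}M^{\beta-3/2}\le\max(L,M)^{3\beta-9/4}. \]
Lemma \ref{lem:young}(i) completes the estimate of $V$.

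Finally, each component of $\Xi$ is a homogeneous polynomial in $\bB$ of degree at most three. By polarization, a bound on the unit ball implies a bound for the associated multilinear map. This gives the Lipschitz property.
\end{proof}

Let $\mathcal W=C([0,T];L^2)\cap L^{16}_tL^4_x$. We call a linear operator \emph{causal} if, for every $t$, it maps functions vanishing on $[0,t]$ to functions vanishing on $[0,t]$.

\begin{theorem}\label{thm:abstract}
Let Assumption \ref{ass} hold. Let $\bB_n$ be a $|\cdot|$-Cauchy sequence of smoothing pairs, and let $Z_n$ and $u_n$ be given by \eqref{eq:Z} and \eqref{eq:cauchy}. There are a random $v^\lin\in\mathcal W$ and a random bounded causal operator $\cG:L^4_tL^2_x\to\mathcal W$ with the following properties.
\begin{itemize}
\item[(i)] Almost surely, the equation
\begin{equation}\label{eq:limit}
 v=v^\lin+\cG(v^2)
\end{equation}
has a unique maximal solution that is locally in $L^8_tL^4_x$. Either $v$ exists on $[0,T]$, and we set $T^*=\infty$, or it exists on $[0,T^*)$ with $0<T^*\le T$ and $\|v\|_{L^8([0,T^*);L^4)}=\infty$. The time $T^*$ is a stopping time.
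\item[(ii)] Let $\tau\le T$ be a random time with $\tau<T^*$. The probability that $u_n$ exists on $[0,\tau]$ tends to one, and $\|u_n-Z_n-v\|_{C([0,\tau];L^2)}\to0$ in probability.
\end{itemize}
Equivalent Cauchy sequences give the same $v^\lin$ and $\cG$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:data}, $\Xi(\bB_n)$ converges in every $L^p(\Omega)$. The limit $\Xi$ depends only on the equivalence class of the sequence, and its operator components are causal. For $F\in L^4_tL^2_x$ we have $\mathcal RF\in C^{3/4}([0,T];\bH^1)$. Consider the linear system
\begin{equation}\label{eq:para}
\begin{aligned}
 h_1&=Y+2\cT^\uparrow(h_1+h_2),\\
 h_2&=f_0+\mathcal RF+2V+4\mathcal Q(h_1+h_2)+2\cT^\downarrow h_2
\end{aligned}
\end{equation}
in $\mathcal B=\cX^0\times\cX^{3/4}$. Let $\mathcal K$ be the operator acting on $(h_1,h_2)$ on the right-hand side. It is causal and maps $\mathcal B$ to $\cX_+^0\times\cX_+^{3/4}$.

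Take a partition $0=t_0<\dots<t_k=T$ of mesh $\varepsilon$, and let $\mathcal B_j$ consist of the elements of $\mathcal B$ that vanish on $[0,t_j]$. Then $\mathcal K\mathcal B\subset\mathcal B_0$ and $\mathcal K\mathcal B_j\subset\mathcal B_j$. By stopping functions at time $t_{j+1}$, we see that $\mathcal K$ induces an operator of norm $O(\varepsilon^{\gamma_1-\gamma})$ on $\mathcal B_j/\mathcal B_{j+1}$. For small $\varepsilon$ it follows that $1-\mathcal K$ is invertible on $\mathcal B$ and on each $\mathcal B_j$. Any time can be included in the partition, so the inverse is causal.

Thus \eqref{eq:para} has a unique solution. Its first line gives $h_1\in\mathcal E$, and $Sh_2\in C([0,T];L^4)$. We may therefore write
\[ S(h_1+h_2)=v^\lin+\cG F, \]
where $v^\lin$ and $\cG$ are as in the statement and depend continuously on $(\Xi,f_0)$.

Suppose that \eqref{eq:limit} has been solved on $[0,t]$. On $I=[t,t+\varepsilon]$ it reads
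\[ v=v^\lin+\cG(1_{[0,t]}v^2)+\cG(1_Iv^2). \]
Since $\|\cdot\|_{L^8(I;L^4)}\le\varepsilon^{1/16}\|\cdot\|_{\mathcal W}$, the right-hand side is a contraction on the unit ball of $L^8(I;L^4)$ for small $\varepsilon$. The step $\varepsilon$ depends only on bounds for $\|v^\lin\|_{\mathcal W}$, $\|\cG\|$ and $\|v\|_{L^8([0,t];L^4)}$. This gives existence, uniqueness and the blow-up alternative. Iterating finitely many times also gives stability: existence on a compact interval persists under small changes of $(v^\lin,\cG)$, and the solution varies continuously in $C_tL^2_x$. On $[0,t]$ all objects depend only on $W^0$ and $W|_{[0,t]}$, so $T^*$ is a stopping time for the augmented filtration.

For a smoothing pair we have $V=\cT^\downarrow Y$ and $\mathcal Q=\cT^\downarrow\cT^\uparrow$. Adding the two lines of \eqref{eq:para} with $F=v^2$ then shows that $f=h_1+h_2$ solves \eqref{eq:mild}, which in turn shows that $f$ is continuous in $\bH^{3/4}$. Hence the solution of \eqref{eq:limit} built from $\Xi(\bB_n)$ is $u_n-Z_n$. Assertion (ii) follows from stability, by passing to almost surely convergent subsequences.
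\end{proof}

\section{Application to quadratic hyperbolic SPDEs}\label{sec:app}

We now verify Assumption \ref{ass} for the operators \eqref{eq:L}.

\subsection{Microlocal analysis}\label{sec:micro}

We recall the facts about Fourier integral operators that we use; see \cite[Chapter 10]{Ku}, \cite[Chapter VIII]{Ta} and \cite[Chapter XXV]{Ho}. Let $p(t,x,\xi)=|\xi|_{g(t)}$ and fix a finite atlas. There is $T_0>0$ such that, for $|t-t'|\le T_0$, the eikonal equations
\[ \partial_t\phi_\pm=\pm p(t,x,\nabla_x\phi_\pm),\qquad\phi_\pm|_{t=t'}=x\cdot\xi \]
have smooth solutions in each chart, homogeneous of degree one in $\xi$. They satisfy $\phi_-(x,\xi)=-\phi_+(x,-\xi)$.

Let $\cI^m_\pm(t,t')$ denote the Fourier integral operators of order $m$ associated with the canonical transformation generated by $\phi_\pm$. Their kernels are smooth outside a small neighbourhood of the diagonal. In a chart, up to a smooth kernel, they have the form
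\[ \int e^{\ii\phi_\pm(x,\xi)-\ii y\cdot\xi}\,k(x,\xi)\,d\xi,\qquad k\in S^m . \]
We call $k$ the amplitude. Let $\mathbf n_\pm=(1,\pm\ii)^\top$ be the eigenvectors of $J$ and $\Pi_\pm=\frac12(1\mp\ii J)$ its eigenprojections, so that $\Pi_+^\top=\Pi_-$. The following facts hold with bounds uniform in the time parameters.
\begin{itemize}
\item[(F1)] An element of $\cI^m_\pm(t,t')$ has order $m$.
\item[(F2)] If $K\in\cI_\pm^m(t,t_0)$ and $K'\in\cI_\pm^{m'}(t',t_0)$, then $KK'^*\in\cI_\pm^{m+m'}(t,t')$. Composition on either side with $Q\in\Psi^{m'}$ maps $\cI^m_\pm$ to $\cI_\pm^{m+m'}$. If $Q$ has symbol $q$, then $QK$ has amplitude $q(x,\nabla_x\phi_\pm)k$ modulo $S^{m+m'-1}$.
\item[(F3)] Let $\cV$ be the propagator of $JA$ plus any smooth family of matrices in $\Psi^0$. Then $\cV(t,t')=\cV_++\cV_-$, with $\cV_\pm\in\cI^0_\pm(t,t')$ and $\Pi_\mp\cV_\pm\in\cI_\pm^{-1}(t,t')$.
\end{itemize}

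For a sign $\epsilon$ we write
\[ \phi_\epsilon=x\cdot\xi+(t-t')h_\epsilon(x,\xi),\qquad h_\epsilon(x,\xi)=\epsilon\,h(x,\epsilon\xi). \]
The function $h$ depends smoothly on $(t,t')$ and equals $p$ at $t=t'$. After decreasing $T_0$, we therefore have
\begin{equation}\label{eq:convex}
 |\nabla_\xi h(x,\xi)-\nabla_\xi h(x,\eta)|\gtrsim|\hat\xi-\hat\eta|,\qquad\hat\xi=\xi/|\xi| ,
\end{equation}
because this holds for $p$ and is stable under $C^2$-small perturbations on the unit sphere.

The following elementary lemma treats phases that are stationary along a line.

\begin{lemma}\label{lem:osc}
Let $D\subset\R^3$ be a ball of fixed radius and let $\lambda\ge0$. Let $\Phi(x,z)$ be real, and $O(\lambda)$ together with all its derivatives for $z\in D$. Let $k(x,z)$ be supported in $z\in D$, and $O(1)$ together with all its derivatives. Assume one of the following.
\begin{itemize}
\item[(a)] $|\nabla_z\Phi|\gtrsim\lambda$.
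\item[(b)] There is a line $\ell$ through the center of $D$, independent of $x$, on which $\Phi$ and $\nabla_z\Phi$ vanish, and $|\nabla_z\Phi|\gtrsim\lambda d$, where $d=\operatorname{dist}(z,\ell)$.
\end{itemize}
Then $\int e^{\ii\Phi}k\,dz$ and all its $x$-derivatives are $O((1+\lambda)^{-1})$.
\end{lemma}

\begin{proof}
We may assume $\lambda\ge1$. Case (a) follows by integration by parts. In case (b), Taylor's formula gives $|\partial_x^\nu\partial_z^\sigma\Phi|\lesssim\lambda d^{2-|\sigma|}$. Hence $\partial_x^\nu(e^{\ii\Phi}k)=e^{\ii\Phi}k_\nu$, with $|\partial_z^\sigma k_\nu|\lesssim d^{-|\sigma|}(1+\lambda d^2)^{|\nu|}$. Use a smooth dyadic partition in $d$. The region $d\lesssim\lambda^{-1/2}$ has volume $O(\lambda^{-1})$. On the region $d\sim2^j\lambda^{-1/2}$, which has volume $O(4^j\lambda^{-1})$, each integration by parts gains a factor $4^{-j}$. Summation over $j\ge0$ gives the claim.
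\end{proof}

We come to the main estimate of this section. To have well-defined products, we assume that the amplitudes lie in $S^{-\infty}$. The constants depend only on their seminorms in the stated classes, and on bounds for the smooth remainders.

\begin{proposition}\label{prop:product}
Let $0\le\theta<1$ and $m<\theta-3$, and let $\epsilon_1,\epsilon_2$ be signs. For $i=1,2$ and finitely many $j$, let $K^j_i\in\cI_{\epsilon_i}^{m^j_i}(t,t')$ have amplitude $k_i^j$, where
\[ m_i^j>\theta-3,\qquad m_1^j+m_2^j=m. \]
If $\epsilon_1=-\epsilon_2$, assume in addition that either $m<-3$ or
\begin{equation}\label{eq:cancel}
 \sum_jk_1^j(x,\xi)\,k_2^j(x,-\xi)\in S^{m-1}.
\end{equation}
Then the operator with kernel $\sum_jK_1^j(x,y)K_2^j(x,y)$ has order $m+3-\theta$, with norms $O(|t-t'|^{-\theta})$.
\end{proposition}

\begin{proof}
{\it First step: Reduction to a pointwise bound.}
We localize $x$ to a compact subset of a chart, and move the part $|\xi|\lesssim1$ of each amplitude into the smooth remainder. A smooth kernel times the kernel of $K_i^j$ gives an operator of order $m_i^j<m+3-\theta$. What remains is the kernel $\int e^{-\ii y\cdot\zeta}q(x,\zeta)\,d\zeta$, where
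\[ q(x,\zeta)=\int e^{\ii\phi_{\epsilon_1}(x,\xi)+\ii\phi_{\epsilon_2}(x,\eta)}\sum_jk_1^j(x,\xi)k_2^j(x,\eta)\,d\eta,\qquad\xi=\zeta-\eta . \]
Let $\tau=t-t'$. We claim that $q=\sum_{\epsilon=\pm}e^{\ii\phi_\epsilon(x,\zeta)}b_\epsilon(x,\zeta)$, with $b_\epsilon$ measurable in $\zeta$ and
\begin{equation}\label{eq:claim}
 |\partial_x^\nu b_\epsilon(x,\zeta)|\lesssim_\nu|\tau|^{-\theta}\langle\zeta\rangle^{m+3-\theta}.
\end{equation}
This suffices. Indeed, by Fourier inversion in $x$, the operator is an integral over $\omega\in\R^3$ of compositions of three factors: a Fourier multiplier bounded by $C_k\langle\omega\rangle^{-k}|\tau|^{-\theta}\langle\zeta\rangle^{m+3-\theta}$ for every $k$, a fixed Fourier integral operator of order zero, and multiplication by $e^{\ii x\cdot\omega}$. Now (F1) applies.

\smallskip\noindent{\it Second step: The phase on a dyadic piece.}
Fix $\zeta\ne0$ and localize smoothly to $|\xi|\sim N$ and $|\eta|\sim N'$. By symmetry we may assume $N'\le N$. Put $\eta=N'z$. After $e^{\ii\phi_\epsilon(x,\zeta)}$ is factored out, the phase is
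\[ \Phi_\epsilon(x,z)=\tau\big(h_{\epsilon_1}(x,\xi)+h_{\epsilon_2}(x,\eta)-h_\epsilon(x,\zeta)\big). \]
With $c_0>0$ small, we distinguish three regimes:
\[
\begin{array}{lll}
\text{(R1)}&|\zeta|\ge c_0N,&\lambda=|\tau|N';\\
\text{(R2)}&|\zeta|<c_0N\text{ and }\epsilon_1=\epsilon_2,&\lambda=|\tau|N;\\
\text{(R3)}&|\zeta|<c_0N\text{ and }\epsilon_1=-\epsilon_2,\quad&\lambda=|\tau||\zeta|.
\end{array}
\]
In (R2) and (R3) we have $N'\sim N$.

The function $\Phi_{\epsilon_1}$ and all its derivatives in $(x,z)$ are $O(\lambda)$. In (R1) this follows from the mean value theorem applied to $h_{\epsilon_1}(\zeta-\eta)-h_{\epsilon_1}(\zeta)$. In (R2) it follows from homogeneity. In (R3) it follows from the mean value theorem and the identity $h_{\epsilon_2}(\eta)=-h_{\epsilon_1}(-\eta)$. If $|\zeta|\lesssim N'$, then $|\tau\zeta|\lesssim\lambda$, so the same bounds hold for $\Phi_{-\epsilon_1}$.

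Let $\ell=\R\zeta$ and $d=\operatorname{dist}(z,\ell)$. By \eqref{eq:convex} and $\xi\wedge\eta=\zeta\wedge\eta$,
\begin{equation}\label{eq:grad}
 |\nabla_z\Phi_\epsilon|\gtrsim|\tau|N'\,|\epsilon_1\hat\xi-\epsilon_2\hat\eta|\ge|\tau|N'\,|\hat\xi\wedge\hat\eta|\sim|\tau|N'\frac{|\zeta|}{N}\,d .
\end{equation}
In (R1) and (R3) the last expression is comparable to $\lambda d$. In (R2) the vectors $\hat\xi$ and $\hat\eta$ are almost opposite, so the first inequality gives $|\nabla_z\Phi_\epsilon|\gtrsim\lambda$.

Now use a partition of unity in $z$, subordinate to boundedly many small balls, each of which is either centered on $\ell$ or at distance $\gtrsim1$ from $\ell$. On the latter balls, case (a) of Lemma \ref{lem:osc} holds with $\epsilon=\epsilon_1$.

Consider a ball centered on $\ell$. On its intersection with $\ell$ we have $\eta=s\zeta$ and $\xi=(1-s)\zeta$, and the signs of $s$ and $1-s$ are constant. If $\epsilon_1\operatorname{sgn}(1-s)\ne\epsilon_2\operatorname{sgn}s$, then $|\epsilon_1\hat\xi-\epsilon_2\hat\eta|\ge1$ on the ball, and (a) holds again with $\epsilon=\epsilon_1$. Otherwise let $\epsilon$ be the common value of these two signs. By homogeneity,
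\[ h_{\epsilon_1}(x,\xi)=(1-s)h_\epsilon(x,\zeta),\qquad h_{\epsilon_2}(x,\eta)=s\,h_\epsilon(x,\zeta),\qquad\epsilon_1\hat\xi=\epsilon_2\hat\eta \]
on $\ell$. Thus $\Phi_\epsilon$ and $\nabla_z\Phi_\epsilon$ vanish on $\ell$ for every $x$. If $\epsilon\ne\epsilon_1$, then $s>1$, so $|\zeta|\lesssim N'$ and the upper bounds on $\Phi_\epsilon$ are available. Hence case (b) holds.

\smallskip\noindent{\it Third step: Summation.}
By Lemma \ref{lem:osc}, each piece contributes to $\partial_x^\nu b_\epsilon$ at most a constant times $N'^3(1+\lambda)^{-\theta}$ times the size of its amplitude. In (R1) we have $N\sim\langle\zeta\rangle$, and the total is bounded by
\[ |\tau|^{-\theta}\sum_j\langle\zeta\rangle^{m_1^j}\sum_{N'\lesssim\langle\zeta\rangle}N'^{\,m_2^j+3-\theta}. \]
In (R2) it is bounded by $|\tau|^{-\theta}\sum_{N\gtrsim\langle\zeta\rangle}N^{m+3-\theta}$. In (R3) it is bounded by
\[ |\tau|^{-\theta}\langle\zeta\rangle^{-\theta}\sum_{N\gtrsim\langle\zeta\rangle}N^{m+3}, \]
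which suffices if $m<-3$. Under \eqref{eq:cancel}, we compare $\eta=\zeta-\xi$ with $-\xi$. This shows that the amplitude in (R3) is $O(\langle\zeta\rangle N^{m-1})$, with all its derivatives in $(x,z)$. The last sum is then replaced by $\langle\zeta\rangle\sum_{N\gtrsim\langle\zeta\rangle}N^{m+2}$, which converges since $m<-2$. In all cases we obtain \eqref{eq:claim}.
\end{proof}

\subsection{Bilinear estimates for hyperbolic PDE with variable coefficients}\label{sec:bilinear}

\begin{definition}
A \emph{wave family} of order $m+s$ is a family of operators
\[ \cS(t)=Q(t)\,\cV(t,0)\,\Lambda^s,\qquad 0\le t\le T, \]
where $\cV$ is a propagator as in (F3) and $Q(t)$ is a smooth family of rows in $\Psi^m$.
\end{definition}

Thus $S$ is a wave family of order $0$. Moreover, $\cV(t,t')=\cU(t',t)^\top$ is the propagator of $-\mathcal A^\top$, which equals $JA$ modulo $\Psi^0$. So $R^\top$ is a wave family of order $-1$.

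\begin{proposition}\label{prop:HS}
Let $0<\delta<1/2$. Let $\cS_1,\cS_2$ be wave families of orders $-a_1,-a_2$, where $a_1,a_2<1+\delta$, and put $\mu=1+\delta-a_1-a_2$. For smooth $\varphi(t,x)$ let $H_I=\int_I\cS_1(t)^\top\varphi(t)\cS_2(t)\,dt$.
\begin{itemize}
\item[(i)] If $a_1+a_2>3/2$, then
\begin{equation}\label{eq:HS}
 \|H_I\|_\HS\lesssim|I|^{1/2+\delta}\sup_t\|\varphi(t)\|_{H^\mu}.
\end{equation}
\item[(ii)] Assume only that $\mu<0$. Let $\cS_i=Q_i\cV\Lambda^s$ with the same $\cV$ and $s$. Suppose that the principal symbols $q_i$ of $Q_i$ satisfy, for large $|\xi|$, the null condition
\begin{equation}\label{eq:null}
 \big(q_1(x,\xi)\mathbf n_+\big)\big(q_2(x,-\xi)\mathbf n_-\big)+\big(q_2(x,\xi)\mathbf n_+\big)\big(q_1(x,-\xi)\mathbf n_-\big)=0 .
\end{equation}
Then \eqref{eq:HS} holds with $H_I+H_I^\top$ in place of $H_I$.
\end{itemize}
Moreover, for any $a_1,a_2<3/2$ with $a_1+a_2>3/2$ and any smooth $\varphi(x)$,
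\begin{equation}\label{eq:fixed}
 \|\Lambda^{-a_1}\varphi\Lambda^{-a_2}\|_\HS\lesssim\|\varphi\|_{H^{3/2-a_1-a_2}}.
\end{equation}
\end{proposition}

\begin{proof}
After cutting $I$ into boundedly many pieces, we may assume $I\subset[t_0,t_0+T_0]$. The bounded factors $\Lambda^{-s}\cV(t_0,0)\Lambda^s$ come out of the integral, so we may replace $\cV(t,0)$ by $\cV(t,t_0)$. We also replace $\Lambda^s$ by $\Lambda^se^{-\varepsilon\Lambda^2}$, which is smoothing and uniformly bounded in $\Psi^s$, and let $\varepsilon\to0$ at the end.

By (F3) we can split $\cS_i=\cS_i^++\cS_i^-$. By (F2),
\[ K_{ij}^\pm(t,t')=\cS_i^\pm(t)\cS_j^\pm(t')^*\in\cI_\pm^{-a_i-a_j}(t,t'). \]
The squared Hilbert--Schmidt norm of $\int_I(\cS_1^{\epsilon_1})^\top\varphi\,\cS_2^{\epsilon_2}\,dt$ equals
\begin{equation}\label{eq:square}
 \int_I\int_I\int_\Sigma\int_\Sigma\varphi(t,x)\,K(t,t',x,y)\,\overline{\varphi(t',y)}\,dx\,dy\,dt\,dt',
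\end{equation}
where $K$ is the pointwise product of the kernels of $K_{11}^{\epsilon_1}$ and $K_{22}^{\epsilon_2}$. We apply Proposition \ref{prop:product} with $\theta=1-2\delta$ and $m=-2a_1-2a_2$, so that $m+3-\theta=2\mu$. Since $\int_I\int_I|t-t'|^{-\theta}\,dt\,dt'\lesssim|I|^{1+2\delta}$, this proves (i). It also bounds the terms with $\epsilon_1=\epsilon_2$ in (ii), for which only $m<\theta-3$ is required.

The remaining terms in (ii) are the operator
\[ \int_I\big((\cS_1^+)^\top\varphi\,\cS_2^-+(\cS_2^+)^\top\varphi\,\cS_1^-\big)\,dt \]
and its transpose. Its squared norm is \eqref{eq:square} with $K=\sum_{i,j}K^+_{ij}K^-_{3-i,3-j}$, the products again being pointwise. By (F2) and (F3), the amplitude of $K_{ij}^\pm$ equals $(q_i(x,\nabla_x\phi_\pm)\mathbf n_\pm)\,k_j^\pm$ modulo one order lower, where the scalar $k_j^\pm$ does not depend on $i$. Since $\nabla_x\phi_-(x,-\xi)=-\nabla_x\phi_+(x,\xi)$, summation over $i$ and \eqref{eq:null} give \eqref{eq:cancel}. Proposition \ref{prop:product} now proves (ii).

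For \eqref{eq:fixed}, apply Proposition \ref{prop:product} with $t=t'$ and $\theta=0$ to the kernels of $\Lambda^{-2a_1}$ and $\Lambda^{-2a_2}$, regularized as above.
\end{proof}

We also need the structure of the covariance. For a smoothing pair, let $\mathbf C(t)$ be the covariance operator of $\cU(t,0)\Gamma(t)=(Z,A^{-1}\partial_tZ)^\top(t)$.

\begin{lemma}\label{lem:cov}
Let $m=2\alpha-2$. Then $\mathbf C=\mathbf D+\mathbf E$, where $\mathbf E(t)$ has order $m-1$ and $\mathbf D(t)\in\Psi^m$ has principal symbol
\begin{equation}\label{eq:cov}
 q(t,x,\xi)\,\Pi_++q(t,x,-\xi)\,\Pi_-
\end{equation}
for a scalar $q\in C^\infty([0,T];S^m)$. Each bound on $\mathbf D$ and $\mathbf E$ depends on finitely many seminorms of $\bB$ in $C^\infty([0,T];\Psi^\alpha)\times\Psi^{\alpha-1}$.
\end{lemma}

\begin{proof}
By It\^o's formula,
\begin{equation}\label{eq:lyap}
 \partial_t\mathbf C=\mathcal A\mathbf C+\mathbf C\mathcal A^\top+e_2e_2^\top(A^{-1}B)(A^{-1}B)^\top,\qquad\mathbf C(0)=B^0(B^0)^\top .
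\end{equation}
The source and the initial value lie in $\Psi^m$, and the latter is a scalar operator. We first solve \eqref{eq:lyap} modulo $\Psi^{m-1}$ by an operator $\mathbf D_0+\mathbf D_1$. Here $\mathbf D_0=Q_+\Pi_++Q_-\Pi_-$, with scalar $Q_\pm\in\Psi^m$ of symbols $q_\pm$. The operator $\mathbf D_1\in\Psi^{m-1}$ is off-diagonal with respect to $\Pi_\pm$ and has symbol $d_1$.

Since $\mathcal A^\top=-JA$ modulo $\Psi^0$, the diagonal blocks of \eqref{eq:lyap} at order $m$ are transport equations
\[ \partial_tq_\pm=\pm\{p,q_\pm\}+b_\pm q_\pm+f_\pm \]
with given $b_\pm\in S^0$ and $f_\pm\in S^m$. We solve them in $S^m$ on $[0,T]$, along the Hamiltonian flow of $p$, with the principal symbol of $\mathbf C(0)$ as initial value. The off-diagonal blocks at order $m$ prescribe $p\,[J,d_1]$ in terms of $q_\pm$ and the source. This determines $d_1$ for large $|\xi|$, because $[J,\cdot]$ is invertible on off-diagonal matrices.

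The difference $\mathbf C-\mathbf D_0-\mathbf D_1$ solves \eqref{eq:lyap} with source and initial value in $\Psi^{m-1}$. Since $\cU$ has order zero, Duhamel's formula shows that $\mathbf C-\mathbf D_0$ has order $m-1$. As $\mathbf C=\mathbf C^\top$, the same holds for $\mathbf C-\mathbf D$, where $\mathbf D=\frac12(\mathbf D_0+\mathbf D_0^\top)$. Transposition exchanges $\Pi_+$ with $\Pi_-$, and $\xi$ with $-\xi$. So \eqref{eq:cov} holds with $q(\xi)=\frac12(q_+(\xi)+q_-(-\xi))$.
\end{proof}

\subsection{Quadratic stochastic wave equations - the case $\alpha<1/4$}\label{sec:below}

Let $\bB=(B,B^0)\in C^\infty([0,T];\Psi^\alpha)\times\Psi^{\alpha-1}$ be a pair of real operators. A \emph{regularization} of $\bB$ is a sequence of smoothing pairs that converges to $\bB$ in $C^\infty([0,T];\Psi^{\alpha'})\times\Psi^{\alpha'-1}$ for every $\alpha'>\alpha$. An example is $\bB_n=\chi(\Lambda/n)\bB$, where $\chi\in C_0^\infty(\R)$ is real and equals one near zero; see \cite[Chapter XII]{Ta}.

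\begin{theorem}\label{thm:main}
Let $\cL$ be any operator of the form \eqref{eq:L}, let $\kappa$ be smooth and real, and let $(u_0,u_1)\in H^{3/4}\times H^{-1/4}$. Let $0\le\alpha<1/4$, let $\bB$ be as above, and define $Z$ by \eqref{eq:Z}. There are an almost surely positive stopping time $T^*\in(0,T]\cup\{\infty\}$ and a process $u=Z+v$ on $[0,T]\cap[0,T^*)$ with the following properties.
\begin{itemize}
\item[(i)] Let $u_n$ be the solutions of \eqref{eq:cauchy} for any regularization of $\bB$, and let $\tau\le T$ be a random time with $\tau<T^*$. Then the probability that $u_n$ exists on $[0,\tau]$ tends to one, and for every $s<-1/2-\alpha$,
\[ \|u_n-u\|_{C([0,\tau];H^s)}\longrightarrow0\qquad\text{in probability}. \]
\item[(ii)] The remainder $v$ is the unique maximal solution of \eqref{eq:limit}. If $T^*\le T$, then $\|v\|_{L^8([0,T^*);L^4)}=\infty$.
\item[(iii)] If $\bB$, $u_0$ and $u_1$ are multiplied by $\varepsilon$, then the probability that $u$ exists on the whole of $[0,T]$ tends to one as $\varepsilon\to0$.
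\end{itemize}
\end{theorem}

\begin{proof}
For $s<-1/2-\alpha$ and $\alpha'$ close to $\alpha$, the operator $\Lambda^{s+\alpha'-1}$ is Hilbert--Schmidt. Doob's inequality then gives $Z_n\to Z$ in $L^2(\Omega;C([0,T];H^s))$. By Theorem \ref{thm:abstract}, assertions (i) and (ii) will follow from Assumption \ref{ass}.

From now on we increase $\alpha$, so that $1/8<\alpha<1/4$ and every regularization converges in $C^\infty([0,T];\Psi^\alpha)\times\Psi^{\alpha-1}$. Let $|\cdot|$ be a sufficiently high seminorm of this space. Choose $\delta>0$ so small that
\[ \beta:=\tfrac12+\alpha+\delta<\tfrac34, \]
and set $\gamma_0=\frac12+\delta$. Condition (A1) holds because $B^0$ and $RB$ have order $\alpha-1$.

\smallskip\noindent{\it First step: Conditions (A2) and (A3).}
Let $\cS_Z=S\Lambda^{\alpha-1}$, a wave family of order $\alpha-1$. Then
\[ Z(t)=\cS_Z(t)\Big(D^0W^0+\int_0^tD(r)\,dW(r)\Big), \]
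where $D^0$ and $D(r)$ are uniformly $L^2$-bounded. The stochastic Fubini theorem and the isometries for single and double Wiener integrals give, for a wave family $\cS$ and smooth $\varphi$,
\begin{align}
 \Big\|\int_I\cS^\top(\varphi Z)\,dt\Big\|_2&\lesssim\sup_{I'\subset I}\Big\|\int_{I'}\cS^\top\varphi\,\cS_Z\,dt\Big\|_\HS,\label{eq:iso1}\\
 \Big\|\int_I\int_\Sigma\varphi\,(Z^2-\E Z^2)\,dx\,dt\Big\|_2&\lesssim\sup_{I'\subset I}\Big\|\int_{I'}\cS_Z^\top\varphi\,\cS_Z\,dt\Big\|_\HS.\label{eq:iso2}
\end{align}
The subintervals that occur here are those of the form $I\cap[r,T]$.

Let $a\in\{\beta,1\}$. If $\cS$ has order $-a$, then Proposition \ref{prop:HS}(i) applies to \eqref{eq:iso1}, with $\mu=\beta-\frac12-a$. The choice $\cS=R^\top\Lambda^{1-a}$, $\varphi=\kappa SP_Mw$ gives
\[ \|P_L\cT_IP_Mw\|_2\lesssim|I|^{\gamma_0}L^{a-1}M^{\beta-1/2-a}. \]
The choice $\cS=S\Lambda^{-a}$, $\varphi=\kappa R^\top P_Lw$ gives
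\[ \|(P_L\cT_IP_M)^\top w\|_2\lesssim|I|^{\gamma_0}M^aL^{\beta-3/2-a}. \]
Taking the minimum over the two values of $a$ proves (A2).

For (A3), use \eqref{eq:iso2} with $\varphi=\kappa R^\top P_Lw$. Proposition \ref{prop:HS}(i) applies because $2(1-\alpha)>3/2$, and here $\mu=2\alpha-1+\delta\le2\beta-2$.

\smallskip\noindent{\it Second step: Condition (A4).}
Let $I'<I$ and $\|w\|,\|w'\|\le1$. Put $\varphi=\kappa R^\top P_Lw'$, $\psi=\kappa SP_Mw$ and $\cV(r)=\cU(0,r)^\top$. Since $\Gamma$ is a martingale, the covariance of $\Gamma(r')$ and $\Gamma(r)$ for $r'<r$ is $\cV(r')^\top\mathbf C(r')\cV(r')$. Therefore
\[ \E\langle\cT_I\cT_{I'}P_Mw,P_Lw'\rangle=\operatorname{tr}(H\Theta), \]
where
\[ H=\int_IS^\top\varphi\,S\,dr,\qquad\Theta=\int_{I'}R\,\psi\,e_1^\top\mathbf C\cV\,dr'. \]
The operator $H$ is symmetric. With $b=\frac34+\frac\delta2$ we thus have
\begin{equation}\label{eq:trace}
 2\,|\operatorname{tr}(H\Theta)|\le\|\Lambda^{-b}H\Lambda^{-b}\|_\HS\;\|\Lambda^b(\Theta+\Theta^\top)\Lambda^b\|_\HS .
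\end{equation}
Each factor involves only one of the two intervals, so caustics between $I'$ and $I$ play no role. By Proposition \ref{prop:HS}(i) with $\mu=-1/2$, the first factor is $O(|I|^{\gamma_0}L^{-3/2})$.

For the second factor we insert $\mathbf C=\mathbf D+\mathbf E$ from Lemma \ref{lem:cov}. The contribution of $\mathbf D$ has the form considered in Proposition \ref{prop:HS}(ii), with $s=b$ and
\[ Q_1=(A^{-1})^\top e_2^\top,\qquad Q_2=e_1^\top\mathbf D,\qquad a_1=1-b,\qquad a_2=2-2\alpha-b . \]
Since $\alpha>1/8$, we have $a_1,a_2<1$. Moreover, $\mu=2\beta-\frac32<0$. By \eqref{eq:cov},
\[ q_1(x,\pm\xi)\mathbf n_\pm=\pm\ii/p(x,\xi),\qquad q_2(x,\pm\xi)\mathbf n_\pm=q(x,\xi), \]
so the null condition \eqref{eq:null} holds. This contribution is therefore $O(|I'|^{\gamma_0}M^{2\beta-3/2})$.

The operator $\mathbf E$ is one order lower than $\mathbf D$, so its contribution is bounded by a constant times
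\[ \int_{I'}\|\Lambda^{-a_1}\psi(r')\Lambda^{-a_2-1/2}\|_\HS\,dr'\lesssim|I'|\,M^{1-a_1-a_2}\le|I'|\,M^{2\beta-3/2}. \]
Here we used \eqref{eq:fixed}, which applies because $a_2+\frac12<\frac32<a_1+a_2+\frac12$. Now \eqref{eq:trace} gives (A4).

\smallskip\noindent{\it Third step: Conclusion.}
Any two regularizations are equivalent Cauchy sequences for $|\cdot|$, so Theorem \ref{thm:abstract} gives (i) and (ii). In the situation of (iii), the components of $\Xi$ are multiplied by positive powers of $\varepsilon$. Hence, almost surely, $v^\lin\to0$ and $\cG$ stays bounded as $\varepsilon\to0$. For small $\varepsilon$, equation \eqref{eq:limit} can then be solved by contraction on all of $[0,T]$.
\end{proof}

\begin{example}[The Klein--Gordon equation on a curved spacetime]
Consider a four-dimensional globally hyperbolic spacetime with a compact Cauchy surface. By \cite{BS}, it is isometric to $\R\times\Sigma$ with a metric $\mathbf g=-\rho^2dt^2+\mathsf g_t$. The operator $\rho^2(-\Box_{\mathbf g}+\mathsf m^2)$ has the form \eqref{eq:L}, with $g(t)=\rho^{-2}\mathsf g_t$. The white noise $\dot W_{\mathbf g}$ of the Lorentzian volume is a smooth positive multiple of $\dot W$. Hence Theorem \ref{thm:main} with $\alpha=0$ solves
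\[ (-\Box_{\mathbf g}+\mathsf m^2)u=u^2-\infty+\dot W_{\mathbf g}. \]
\end{example}

\begin{example}[Gaussian free field data]
Let $g$ be independent of time and $B^0=\Lambda^{-1}$. The random parts of $u(0)$ and $\partial_tu(0)$ are then a massive Gaussian free field and a spatial white noise. The choice $\cL=\partial_t^2+\partial_t+1-\Delta_g$, $B=\sqrt2$ gives the damped stochastic equation on $(\Sigma,g)$. The choice $\cL=\partial_t^2+1-\Delta_g$, $B=0$ gives the deterministic equation with these random data.
\end{example}

\subsection{Quadratic stochastic wave equations - the case $\alpha\ge1/4$}\label{sec:above}

The construction above starts from the second Picard iterate $SY$. We finally show that no choice of the coefficients of $\cL$ keeps its variance bounded at $\alpha=1/4$. On the flat torus the divergence is due to Oh and Okamoto \cite{OO}.

\begin{theorem}\label{thm:sharp}
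Let $\cL$ be any operator of the form \eqref{eq:L}, let $\kappa=1$ and let $1/4\le\alpha\le1$. Let $Y_n$ correspond to $B_n=\chi(\Lambda/n)\Lambda^\alpha$ and $B_n^0=0$. Then, for every sufficiently small $t>0$,
\[ \E\Big|\int_\Sigma S(t)Y_n(t)\,dx\Big|^2\longrightarrow\infty . \]
\end{theorem}

\begin{proof}
The integral equals $\int_0^t\int_\Sigma\varphi\,(Z_n^2-\E Z_n^2)\,dx\,dr$, where $\varphi(r)=(S(t)R(r))^\top1$. The function $\varphi$ is smooth and equals $t-r+O((t-r)^2)$. So $\varphi\ge(t-r)/2$ if $t$ is small.

Let $I=[t/2,3t/4]$, and let $C_n$ be the covariance function of $Z_n$. The variance in question is $2\iint(\varphi\otimes\varphi)\,C_n^2$. It dominates a constant times $\|C_n\|^2_{L^2((I\times\Sigma)^2)}$. On $I\times\Sigma$, the function $C_n$ is the kernel of $\mathcal Z\chi(\Lambda/n)^2\mathcal Z^\top$, where
\[ \mathcal Zh(r)=\int_0^rS(r)R(r')\Lambda^\alpha h(r')\,dr' \]
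defines a bounded operator from $L^2([0,t]\times\Sigma)$ to $L^2(I\times\Sigma)$. Suppose that the variances are bounded along a subsequence. By lower semicontinuity, $\mathcal Z\mathcal Z^\top$ is then Hilbert--Schmidt, so $\mathcal Z$ lies in the Schatten class $\mathfrak S_4$.

Let $\chi_0(r)$ be smooth, equal to zero near $r=0$ and equal to one on $I$. The map $w\mapsto h=\Lambda^{-\alpha}[\cL,\chi_0]S\Lambda^{\alpha-1}w$ is bounded from $\bH^0$ to $L^2([0,t]\times\Sigma)$, and $\mathcal Zh=S\Lambda^{\alpha-1}w$ on $I$. Hence $S\Lambda^{\alpha-1}:\bH^0\to L^2(I\times\Sigma)$ lies in $\mathfrak S_4$.

Next let $\chi_1(r)$ increase smoothly from zero to one inside $I$. Duhamel's formula for $\chi_1Sw$ gives $w=\int_IR\,[\cL,\chi_1]Sw\,dr$. We integrate by parts in $r$ and use that $R$ and $\partial_rR$ are $L^2$-bounded. This yields $\|w\|\lesssim\|Sw\|_{L^2(I\times\Sigma)}$. It follows that $\Lambda^{\alpha-1}\in\mathfrak S_4$. By Weyl's law this means $\sum_kk^{-4(1-\alpha)/3}<\infty$, which is false for $\alpha\ge1/4$.
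\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} A.~Ascanelli and A.~S\"u\ss. Random-field solutions to linear hyperbolic stochastic partial differential equations with variable coefficients. \emph{Stochastic Process. Appl.} 128 (2018).

\bibitem{BDFT} I.~Bailleul, N.~V. Dang, L.~Ferdinand and T.~D. T\^o. $\Phi^4_3$ measures on compact Riemannian $3$-manifolds. arXiv:2304.10185.

\bibitem{BS} A.~N. Bernal and M.~S\'anchez. Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes. \emph{Comm. Math. Phys.} 257 (2005).

\bibitem{Br} B.~Bringmann. Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: dynamics. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{BDNY} B.~Bringmann, Y.~Deng, A.~R. Nahmod and H.~Yue. Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation. \emph{Invent. Math.} 236 (2024).

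\bibitem{BT} N.~Burq and N.~Tzvetkov. Random data Cauchy theory for supercritical wave equations I: local theory. \emph{Invent. Math.} 173 (2008).

\bibitem{CLO} A.~Chapouto, J.~Li and T.~Oh. Fourier restriction norm method adapted to controlled paths: stochastic wave equations. arXiv:2607.07618.

\bibitem{DNY} Y.~Deng, A.~R. Nahmod and H.~Yue. Random tensors, propagation of randomness, and nonlinear dispersive equations. \emph{Invent. Math.} 228 (2022).

\bibitem{De} A.~Deya. On a non-linear 2D fractional wave equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).

\bibitem{FK} D.~Foschi and S.~Klainerman. Bilinear space-time estimates for homogeneous wave equations. \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem{Gu} M.~Gubinelli. Rough solutions for the periodic Korteweg--de Vries equation. \emph{Commun. Pure Appl. Anal.} 11 (2012).

\bibitem{GKO1} M.~Gubinelli, H.~Koch and T.~Oh. Renormalization of the two-dimensional stochastic nonlinear wave equations. \emph{Trans. Amer. Math. Soc.} 370 (2018).

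\bibitem{GKO2} M.~Gubinelli, H.~Koch and T.~Oh. Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity. \emph{J. Eur. Math. Soc.} 26 (2024), 817--874.

\bibitem{Ho} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators IV}. Springer, 1985.

\bibitem{Ja} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{Ka} C.~Kaneshiro. A new proof of the abstract random tensor estimate by Deng, Nahmod, and Yue. arXiv:2512.02250.

\bibitem{Ku} H.~Kumano-go. \emph{Pseudo-Differential Operators}. MIT Press, 1981.

\bibitem{LLLOT} G.~Li, J.~Li, S.~Liu, T.~Oh and N.~Tzvetkov. Probabilistic well-posedness of dispersive PDEs beyond variance blowup II: quadratic nonlinear wave equation. arXiv:2611.30936.

\bibitem{OO} T.~Oh and M.~Okamoto. Comparing the stochastic nonlinear wave and heat equations: a case study. \emph{Electron. J. Probab.} 26 (2021).

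\bibitem{OOT} T.~Oh, M.~Okamoto and L.~Tolomeo. Stochastic quantization of the $\Phi^3_3$-model. arXiv:2108.06777.

\bibitem{ORT} T.~Oh, T.~Robert and N.~Tzvetkov. Stochastic nonlinear wave dynamics on compact surfaces. \emph{Ann. H. Lebesgue} 6 (2023), 161--223.

\bibitem{Ta} M.~E. Taylor. \emph{Pseudodifferential Operators}. Princeton University Press, 1981.

\bibitem{Tr} J.~A. Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.} 8 (2015).

\bibitem{WZZ} X.~Wang, A.~Zhang and C.~Zhang. Strichartz estimates for orthonormal systems on compact manifolds. arXiv:2503.08504.

\bibitem{Zh} G.~Zhao. A singular stochastic wave--Klein--Gordon system with rough Gaussian forcing and distinct propagation speeds. arXiv:2607.10813.

\end{thebibliography}

\end{document}
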